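\documentclass[11pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{notation}{Notation}[section]
\newtheorem{question}{Question}

\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{{\bf Eigenvectors of sparse random graphs: Exactly two nodal domains}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dekel, Lee and Linial proved that, for fixed $p$, every eigenvector of $G(n,p)$ has a bounded number of nodal domains. Arora and Bhaskara showed that there are exactly two for every eigenvector but the first, provided that $p\ge n^{-1/19+o(1)}$. We prove that there are exactly two as soon as $np\ge C\log n$. In fact, a constant fraction of the neighbors of every vertex lies in each domain. The condition is optimal up to the value of $C$: if $np=\beta\log n$ with $\beta<1/(\log 4-1)\approx 2.59$, the last eigenvector has at least $np$ nodal domains. Along the way we obtain the bound $\|f\|_\infty=O(\sqrt{\log n/n})$ for all non-first eigenvectors when $np\ge C\log n$.
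\end{abstract}

\section{Introduction}

An eigenvector of the adjacency matrix of a graph sorts the vertices by sign, and the connected pieces of the two classes are its nodal domains. On a manifold, one expects eigenfunctions of high energy to have many nodal domains. Dekel, Lee and Linial \cite{DLL} discovered that dense random graphs behave very differently. The purpose of this paper is to determine, up to a constant factor, the density at which this behavior sets in.

\begin{definition}
Let $G=(V,E)$ be a graph and $f:V\to\R$. A {\em weak nodal domain} of $f$ is a set that is maximal among the connected sets on which $f\ge0$ throughout or $f\le 0$ throughout. {\em Strong nodal domains} are defined in the same way with strict inequalities.
\end{definition}

The main theorem of \cite{DLL} concerns $G(n,p)$ with $p$ fixed. It states that almost surely, for every eigenvector, all but $O_p(1)$ {\em exceptional} vertices lie in the two largest weak domains. Arora and Bhaskara \cite{AB} removed the exceptional vertices and allowed $p\ge n^{-1/19+o(1)}$. To our knowledge this is the widest range in which the count has been established. Nguyen, Tao and Vu \cite{NTV}, and Lopatto and Luh \cite{LL} for sparser graphs, showed that weak and strong domains coincide. Rudelson \cite[\S5.2]{Rud} proved that for fixed $p$ every vertex has $n/\mathrm{polylog}\,n$ neighbors of the opposite sign, and Huang and Rudelson \cite{HR} studied the sizes of the two domains.

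At the other extreme, Ganguly, McKenzie, Mohanty and Srivastava \cite{GMMS} showed that in random regular graphs of fixed degree, the eigenvectors with the most negative eigenvalues have many nodal domains. They also record a question of Eldan, Huang and Rudelson, who asked whether the last eigenvector of a sparse $G(n,p)$ has more than two. These results leave open all average degrees between a constant and about $n^{18/19}$.

\begin{question}
How large must $p$ be for every non-first eigenvector of $G(n,p)$ to have exactly two nodal domains?
\end{question}

Our main theorem shows that logarithmic degree is enough.

\begin{theorem}\label{thm:main}
For every $D>0$ there are $C,c>0$ such that the following holds for large $n$. Let $C\log n/n\le p\le 1-n^{-1/2}$ and $G\sim G(n,p)$. With probability at least $1-n^{-D}$, every non-first unit eigenvector $f$ of $G$ has these properties.
\begin{enumerate}
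\item[(i)] There are exactly two strong nodal domains, $\{f>0\}$ and $\{f<0\}$, and exactly two weak nodal domains, $\{f\ge0\}$ and $\{f\le0\}$.
\item[(ii)] Every vertex has at least $cnp$ neighbors at which $f\ge c/\sqrt n$, and at least $cnp$ neighbors at which $f\le -c/\sqrt n$.
\item[(iii)] $\frac1n\sum_{v}\exp(cnf(v)^2)\le2$. In particular, $\|f\|_\infty\le \sqrt{\log(2n)/(cn)}$.
\end{enumerate}
\end{theorem}

Part (iii) addresses the question about $\|f\|_\infty$ raised in \cite[\S3.3]{DLL}. For $np\ge C\log n$, He, Knowles and Marcozzi \cite{HKM} proved $\|f\|_\infty\le n^{-1/2+o(1)}$. Henheik and Knowles \cite{HK} recently reached the order $\sqrt{\log n/n}$, which is that of a uniformly random unit vector, for bulk eigenvectors and $np\ge C(\log n)^2$. They remark that it is unclear whether this order persists down to logarithmic degree. Part (iii) shows that it does, and includes the spectral edges. Their estimate holds in every deterministic direction, whereas ours concerns only the coordinates.

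Below the connectivity threshold $np=\log n$, part (i) fails because of isolated vertices. It also fails for some distance above that threshold.

\begin{theorem}\label{thm:lower}
Fix $0<\beta<1/(\log4-1)$ and let $np=\beta\log n$. Almost surely, every eigenvector belonging to the least eigenvalue of $G(n,p)$ has at least $np$ nodal domains, both weak and strong, that consist of a single vertex.
\end{theorem}

Thus the answer to the question of Eldan, Huang and Rudelson changes at $np=\Theta(\log n)$. Theorem \ref{thm:lower} is proved in Appendix \ref{app:lower}.

\subsection{Overview of our approach}

As in \cite{DLL,AB}, the main task is to exclude a vertex $v$ whose neighbors all have the same sign. There, the eigenvalue equation is used to show that $f$ would be small on the neighborhood of $v$, and this is contradicted by a lower bound on the mass of $f$ on large sets. We treat the neighborhood as a random sample instead. Let $S$ be a group of $O(\log n)$ neighbors of $v$, and expose the whole graph except for the edges from $v$ to $S$. We show that the exposed edges determine a list of $n^{O(1)}$ vectors such that every eigenvector is close to one on the list. A random set of size a large multiple of $\log n$ samples all of them faithfully, so it sees both signs.

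For this to work without losing logarithmic factors, we must bound the operator norm of $\log n\times\log n$ submatrices of the resolvent at distance $O(\log n/n)$ from the real axis. This is Theorem \ref{thm:res}. Its proof follows the Schur complement and continuity scheme of \cite{ESY,EKYY,HKM}, and uses the standard decoupling of a quadratic form by splitting its index set. The new ingredient is a random partition of the vertices into blocks of size about $\log n$. A vector that has bounded norm on every block has subgaussian entries (Lemma \ref{lem:blocks}). Sparse linear forms with subgaussian coefficients concentrate well (Lemma \ref{lem:conc}), and this concentration improves the bound on the blocks.

\subsection{Preliminaries}

Throughout, $V=[n]$, $n$ is large, and logarithms are natural. We write $A$ for the adjacency matrix of $G\sim G(n,p)$, $J$ for the all-ones matrix and $\Gamma(v)$ for the neighborhood of $v$. Eigenvectors are real and have unit length. One is {\em non-first} if its eigenvalue is not the largest. ``Almost surely'' means with probability $1-o(1)$.

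\begin{notation}
We assume $p\le1-n^{-1/2}$ and put
\[
d=np(1-p),\qquad r=\lceil\log n\rceil,\qquad W=A/\sqrt d,\qquad \mu=p/\sqrt d,\qquad H=W-\mu J .
\]
From now on, eigenvalues are those of $W$.
\end{notation}

Note that $\mu\le n^{-1/4}$ and $\mu n\ge\sqrt{np}$. The entries of $H$ above the diagonal are independent, have mean $0$ and variance $1/n$, and are bounded by $d^{-1/2}$. Since $d\ge\frac12\min\{np,\sqrt n\}$, we can make $d/r$ exceed any given constant by taking $C$ large in Theorem \ref{thm:main}.

\begin{notation}
$\|\cdot\|$ is the Euclidean or operator norm, and $\preceq$ is the positive semidefinite order. For $x\in\CC^V$ and $S\subseteq V$, $x_S$ is the restriction of $x$ to $S$, extended by zero when convenient. Submatrices are written $M_{SS'}$. For $\im z>0$, the resolvent is $R=R(z)=(W-z)^{-1}$. For $U=V\setminus S$, we let $R^{(S)}$ be the matrix $(W_{UU}-z)^{-1}$, padded with zeros to size $n\times n$.
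\end{notation}

Each $R^{(S)}$ is complex symmetric, has norm at most $1/\im z$, and satisfies
\begin{equation}\label{eq:ward}
\|R^{(S)}x\|^2=\frac{\im (x^\top R^{(S)}x)}{\im z}\qquad(x\in\R^V).
\end{equation}

\begin{definition}
The subgaussian norm of $y\in\CC^V$ is
\[
\|y\|_\psi=\inf\Big\{t>0:\ \frac1n\sum_{u\in V}\exp(|y_u|^2/t^2)\le2\Big\}.
\]
\end{definition}

\begin{definition}
Order $V$ uniformly at random, independently of $G$, and cut the ordering at predetermined places into intervals of length $r$ or $r+1$. These sets are the {\em blocks}.
\end{definition}

\section{Spectral properties of sparse random matrices}

We need one result from the literature.

\begin{theorem}[Tail bound for the norm]\label{thm:norm}
For every $D>0$ there is $C_0$ such that $\Pr[\|H\|>C_0]\le n^{-D-1}$ whenever $d\ge\log n$.
\end{theorem}

\begin{proof}
Lei and Rinaldo \cite[Thm.~5.2]{LR} prove that if $np\ge\log n$, then $\|A-\mathbb EA\|=O_D(\sqrt{np})$ with probability at least $1-n^{-D-1}$. Apply this to $G$ if $p\le\frac12$ and to its complement otherwise, and note that $H=(A-\mathbb EA)/\sqrt d-\mu I$.
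\end{proof}

Since $\mu J$ is positive semidefinite of rank one, $\|H\|\le C_0$ implies that all non-first eigenvalues lie in $[-C_0,C_0]$.

\begin{lemma}[Blocks detect heavy tails]\label{lem:blocks}
Fix $y\in\CC^V$. With probability at least $1-\exp(-n^{1/4})$,
\[
\sqrt r\,\|y\|_\psi\le8\max_{T\ \mathrm{a\ block}}\|y_T\| .
\]
The same holds conditionally on one of the blocks, if $y$ vanishes on that block.
\end{lemma}

\begin{proof}
Scale $y$ so that $x=\sqrt r\,y$ has $\|x\|_\psi=8$. We must find a block with $\|y_T\|\ge1$, so we may assume $\|y\|_\infty\le1$. Let $Q_j=\{u:|y_u|^2>1/j\}$. We claim that $|Q_j|>2n^{1-1/(4j)}$ for some $1\le j\le r$.

Suppose not. For $1\le s\le\sqrt r$, take $j=\lceil r/s^2\rceil\le 2r/s^2$. The fraction of vertices with $|x_u|>s$ is then at most $2n^{-1/(4j)}\le2e^{-s^2/16}$. The last bound is trivially valid for $s<1$ and $s>\sqrt r$ as well. Integrating it gives $\frac1n\sum_u e^{|x_u|^2/49}\le1+\frac{32}{33}$, so $\|x\|_\psi\le7$, a contradiction.

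Take $j$ as in the claim, and expose $\lceil\sqrt n\rceil$ blocks one vertex at a time, avoiding the conditioned block if there is one. Fewer than $n^{3/4}\le|Q_j|/2$ vertices are exposed in total. Hence each new vertex lies in $Q_j$ with conditional probability at least $n^{-1/(4j)}$. So with conditional probability at least $n^{-1/4}$, the first $j$ vertices of a new block $T$ all lie in $Q_j$, and then $\|y_T\|>1$. The probability that this never happens is at most $\exp(-n^{1/4})$.
\end{proof}

Let $K$ be a large constant, and set
\[
\delta=K^{-1/16},\qquad \eta=\frac{Kr}{n},\qquad
\tn{y}=\max\Big\{\sqrt r\,\|y\|_\psi,\ K^{1/4}\sqrt{r/n}\,\|y\|\Big\}.
\]
The last expression is a norm on $\CC^V$, and it does not increase when coordinates are replaced by zero. For $T\subseteq V$, let $B_T$ and $Y_T$ be the $V\times T$ submatrices of $W$ and $H$ respectively, with the rows indexed by $T$ replaced by zero.

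\begin{lemma}[Tail bounds for sparse forms]\label{lem:conc}
For every $a>0$, the following holds if $K$ is large enough and $d\ge Kr$. Fix a set $T$ of $r$ or $r+1$ vertices.
\begin{enumerate}
\item[(i)] For fixed $y\in\CC^V$ and a fixed unit vector $\alpha\in\R^T$,
$\Pr\big[|y^\top Y_T\alpha|>\delta\tn y\big]\le n^{-a}$.
\item[(ii)] For a fixed complex diagonal matrix $\Delta$ that vanishes on $T$,
\[
\Pr\Big[\big\|Y_T^\top\Delta Y_T-\tfrac1n(\tr\Delta)I\big\|>\delta\|\Delta\|\Big]\le n^{-a}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
By separating real and imaginary parts, it suffices to treat real $y$ and $\Delta$, with $\delta/2$ in place of $\delta$.

(i) Assume $\tn y\le1$, and put $x=\sqrt r\,y$ and $\tau=K^{1/8}$. The variable $\tau r\,y^\top Y_T\alpha$ is the sum, over $u\notin T$ and $t\in T$, of the independent centered terms $\tau\sqrt r\,x_u\alpha_tH_{ut}$. Each is bounded by $\tau\sqrt{r/d}\,|x_u|\le|x_u|$. From $e^s\le1+s+\frac12s^2e^{|s|}$ and the Cauchy--Schwarz inequality,
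\[
\log\mathbb E\,e^{\tau r\,y^\top Y_T\alpha}\le\frac{\tau^2r}{2n}\sum_ux_u^2e^{|x_u|}
\le\frac{\tau^2r}2\Big(\frac1n\sum_ux_u^2\Big)^{1/2}\Big(\frac1n\sum_ux_u^2e^{2|x_u|}\Big)^{1/2}.
\]
The first average is at most $K^{-1/2}=\tau^{-4}$. The second is bounded by an absolute constant, because $\|x\|_\psi\le1$. So the right side is at most $C'r$ with $C'$ absolute. The same is true for $-y$, and Markov's inequality gives
\[
\Pr\big[|y^\top Y_T\alpha|>\delta/2\big]\le2\exp\big((C'-K^{1/16}/2)r\big).
\]

(ii) Assume $\|\Delta\|\le1$. A diagonal entry $\sum_u\Delta_{uu}H_{ut}^2$ has mean $\frac1n\tr\Delta$, variance at most $1/d$, and independent terms bounded by $1/d$. By Bernstein's inequality, it deviates from its mean by more than $\delta/4$ with probability at most $2\exp(-\delta^2Kr/40)$.

An off-diagonal entry $\sum_u\Delta_{uu}H_{ut}H_{ut'}$ has variance at most $\sigma^2=1/n$, and independent centered terms bounded by $h=1/(Kr)$. By Bennett's inequality, its modulus exceeds $s=\delta/(4r)$ with probability at most
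\[
2\Big(\frac{e\sigma^2}{hs}\Big)^{s/h}=2\Big(\frac{4eKr^2}{\delta n}\Big)^{\delta K/4}.
\]
Outside these $O(r^2)$ events, the symmetric matrix in question has absolute row sums at most $\delta/2$, and hence norm at most $\delta/2$.
\end{proof}

We come to the main estimate.

\begin{theorem}[The resolvent is bounded on blocks]\label{thm:res}
For every $D>0$ there are $L,K\ge1$ such that, if $d\ge Kr$, the following holds with probability at least $1-n^{-D}$. We have $\|H\|\le C_0$, and
\[
\|R(E+i\eta)_{TT'}\|\le L,\qquad \|R^{(v)}(E+i\eta)_{TT'}\|\le L
\]
for all $E\in[-C_0,C_0]$, all vertices $v$, and all blocks $T,T'$, equal or not.
\end{theorem}

\begin{proof}
We work in the rectangle $\mathcal D=\{z:|\re z|\le C_0,\ \eta\le\im z\le40\}$. Put $Z=C_0+40$ and $L_0=6(Z+1)$. Constants in $O(\cdot)$ may depend on $D$ but not on $K$, which is chosen last. Until the final paragraph, $T$ and $T'$ are distinct blocks, and $R'=R^{(T\cup T')}$.

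\medskip\noindent{\bf Identities.}
Eliminating the coordinates outside $T$ from the system $(W-z)y=x$ gives, for all $x\in\CC^V$,
\begin{align}
(R_{TT})^{-1}&=W_{TT}-z-B_T^\top R^{(T)}B_T,\label{eq:schur}\\
(Rx)_T&=R_{TT}\big(x_T-B_T^\top R^{(T)}x\big),\qquad
R^{(T)}x=(Rx)_{V\setminus T}+R^{(T)}B_T(Rx)_T.\notag
\end{align}
Let $X_{T'T}$ consist of the rows of $R^{(T)}B_T$ indexed by $T'$. The last two identities imply
\begin{equation}\label{eq:X}
R_{T'T}=-X_{T'T}R_{TT},\qquad R_{T'T'}=R^{(T)}_{T'T'}+X_{T'T}R_{TT}X_{T'T}^\top .
\end{equation}
Applied to the graph $G-T$ and the block $T'$, they read
\begin{align}
(R^{(T)}x)_{T'}&=R^{(T)}_{T'T'}\big(x_{T'}-B_{T'}^\top R'x\big),\label{eq:in}\\
R'x&=(R^{(T)}x)_{V\setminus T'}+R'B_{T'}(R^{(T)}x)_{T'}.\label{eq:out}
\end{align}

\medskip\noindent{\bf Test vectors.}
For each possible block $T$, fix a $\frac14$-net $\mathcal N_T$ of the unit sphere of $\R^T$, of size at most $9^{r+1}$. A linear map $F$ from $\CC^T$ to a complex normed space has norm at most $\frac43\sqrt2\max_{\mathcal N_T}\|F\alpha\|\le2\max_{\mathcal N_T}\|F\alpha\|$. A complex symmetric matrix $Q$ has norm at most $4\max_{\mathcal N_T}|\alpha^\top Q\alpha|$.

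Label the vertices by distinct vectors in $\mathbb F_2^{\lceil\log_2n\rceil}$. For $s$ in this space, let $\Sigma_s$ be the diagonal matrix with entries $(-1)^{s\cdot u}$. The {\em test vectors} of $T$ are
\[
\Sigma_sY_T\alpha\quad(\text{all } s \text{ and all }\alpha\in\mathcal N_T)\qquad\text{and}\qquad \omega=\mu\sqrt{2r}\,\1 .
\]
There are at most $n^4$ of them, and $\zeta$ will always denote one of them. The vector $\omega$ accounts for the mean of $W$: for every unit $\alpha\in\CC^T$,
\begin{equation}\label{eq:BY}
B_T\alpha=Y_T\alpha+\gamma\,\omega_{V\setminus T}\qquad\text{for some }|\gamma|\le1 .
\end{equation}
Given $s$ and $\xi=Y_T\alpha$, we write $\xi_\pm=\frac12(\xi\pm\Sigma_s\xi)$. These are the restrictions of $\xi$ to the sets $\{u:s\cdot u=0\}$ and $\{u:s\cdot u=1\}$.

\medskip\noindent{\bf The good event.}
Take a rectangular grid in $\mathcal D$ with mesh at most $n^{-4}$ and $O(n^8)$ points, containing the corners. We claim that for large $K$, with probability at least $1-n^{-D}$, the following hold for all grid points $z$ and all $T,T',\zeta,s$, $\alpha\in\mathcal N_T$ and $\alpha'\in\mathcal N_{T'}$.
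\begin{enumerate}
\item[(a)] $\|H\|\le C_0$, and the principal submatrices of $W$ and $H$ on $T\cup T'$ have norm at most $\delta$.
\item[(b)] $\|Y_T\|\le2$, and $\|Y_T^\top\Delta Y_T-\frac1n(\tr\Delta)I\|\le\delta\|\Delta\|$, where $\Delta$ is the diagonal part of $R^{(T)}$.
\item[(c)] $\sqrt r\,\|R^{(T)}\zeta\|_\psi\le8\max_{T''\ne T}\|(R^{(T)}\zeta)_{T''}\|$, the maximum being over blocks.
\item[(d)] $|(Y_{T'}\alpha')^\top R'\zeta|\le\delta\tn{R'\zeta}$.
\item[(e)] $|\xi_+^\top R^{(T)}\xi_-|\le\delta\tn{R^{(T)}\xi_-}$, where $\xi=Y_T\alpha$.
\end{enumerate}
There are at most $n^{20}$ conditions, so we can check them one at a time.

The first part of (a) is Theorem \ref{thm:norm}. For the second, the two submatrices differ by $O(\mu r)=o(1)$, so consider $W$. If $p\ge n^{-1/2}$, its submatrix has norm at most $3r/\sqrt d=o(1)$. If $p<n^{-1/2}$, then $T\cup T'$ spans at most $\sqrt r$ edges, except with probability $(9r^2p)^{\sqrt r}$. The squared Frobenius norm is then at most $2\sqrt r/d=o(1)$.

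Condition (b) is Lemma \ref{lem:conc}(ii), applied to the identity on $V\setminus T$ and, conditionally on $G-T$, to $\Delta$. For (c), condition on $G$ and $T$. This determines $R^{(T)}\zeta$, and Lemma \ref{lem:blocks} applies.

For (d) and (e), fix the blocks and use Lemma \ref{lem:conc}(i) conditionally. In (d), the vector $R'\zeta$ is supported on $V\setminus(T\cup T')$ and is independent of the edges between that set and $T'$. In (e), the restriction of $R^{(T)}\xi_-$ to $\{u\notin T:s\cdot u=0\}$ is independent of the edges between that set and $T$. This proves the claim.

The rest of the proof is deterministic and assumes (a)--(e). All test vectors now have norm at most $n^{1/3}$.

\medskip\noindent{\bf The contribution of the mean.}
Let $S$ be $T$ or $T\cup T'$, and $U=V\setminus S$. We have $\mu|U|\1_U=(W_{UU}-z)\1_U-(H_{UU}-z)\1_U$. Therefore $R^{(S)}\omega=w_1+R^{(S)}w_2$ with $\|w_1\|,\|w_2\|=O(\sqrt{r/n})$. It follows that
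\begin{equation}\label{eq:mean1}
\|R^{(S)}\omega\|=O\big(\sqrt{r/n}\,/\im z\big),
\end{equation}
and that $|\omega^\top R^{(S)}x|=O(\sqrt{r/n})\,(\|x\|+\|R^{(S)}x\|)$ for every $x$. In particular,
\begin{equation}\label{eq:mean2}
\tn{R^{(S)}\zeta}\le2\quad\Longrightarrow\quad |\omega^\top R^{(S)}\zeta|=o(1)+O(K^{-1/4})=O(\delta).
\end{equation}

\medskip\noindent{\bf A self-improving bound.}
Define
\[
\Phi(z)=\max_{T\ne T',\,\zeta}\ \max\Big\{10\,\|(R^{(T)}\zeta)_{T'}\|,\ \ K^{1/4}\sqrt{r/n}\,\|R^{(T)}\zeta\|,\ \ \|R_{TT}\|/L_0\Big\}.
\]
We show that at a grid point, $\Phi(z)\le1$ implies $\Phi(z)\le\frac12$. Step 1 draws consequences from the hypothesis, and Steps 2--4 improve the three terms in turn.

\smallskip
{\em Step 1.} By (c), $\tn{R^{(T)}\zeta}\le1$ for every test vector. By \eqref{eq:BY} and the net bound,
\[
\tn{R^{(T)}B_T\alpha}\le3\|\alpha\|\quad(\alpha\in\CC^T),\qquad \|X_{T'T}\|\le3\max_\zeta\|(R^{(T)}\zeta)_{T'}\|\le\tfrac3{10}.
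\]
Hence $\|R^{(T)}_{T'T'}\|\le2L_0$ by \eqref{eq:X}. Let $N$ be the larger of the norms of $R'B_T$ and $R'B_{T'}$, as maps from $\|\cdot\|$ to $\tn{\cdot}$. Use \eqref{eq:out} with $x=B_T\alpha$, and again with $T$ and $T'$ exchanged. This gives $N\le3+\frac3{10}N$, so $N\le5$. Now \eqref{eq:out} with $x=\zeta$ yields
\[
\tn{R'\zeta}\le1+\tfrac5{10}\le2 .
\]

\smallskip
{\em Step 2.} By (d) and the net bound, $\|Y_{T'}^\top R'\zeta\|\le4\delta$. By \eqref{eq:BY} and \eqref{eq:mean2}, it follows that $\|B_{T'}^\top R'\zeta\|=O(\delta)$. Also $\|\zeta_{T'}\|\le\delta$, by (a) when $\zeta\neq\omega$ and by $\mu r=o(1)$ when $\zeta=\omega$. So \eqref{eq:in} gives
\begin{equation}\label{eq:step2}
\|(R^{(T)}\zeta)_{T'}\|=O(\delta),\qquad\text{and hence}\qquad\|X_{T'T}\|=O(\delta).
\end{equation}

\smallskip
{\em Step 3.} Let $\xi=Y_T\alpha$ with $\alpha\in\mathcal N_T$. Put $q(s)=(\Sigma_s\xi)^\top R^{(T)}(\Sigma_s\xi)$ and $m_T=\frac1n\tr R^{(T)}$. The vector $\xi_-$ is half the difference of two test vectors, so (e) gives
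\[
|q(0)-q(s)|=4|\xi_+^\top R^{(T)}\xi_-|\le4\delta .
\]
Averaging over $s$ removes the off-diagonal terms of $q(s)$ and leaves $\sum_uR^{(T)}_{uu}\xi_u^2$. By (b) and Step 1, this sum is $m_T+O(\delta)$. Therefore
\begin{equation}\label{eq:step3}
q(s)=m_T+O(\delta)=O(1)\qquad\text{for every }s .
\end{equation}
By \eqref{eq:ward}, $\|R^{(T)}\zeta\|^2=O(1/\eta)$ for $\zeta\ne\omega$. By \eqref{eq:mean1}, the same holds for $\zeta=\omega$. As $\eta=Kr/n$, the second term of $\Phi$ is $O(K^{-1/4})$.

\smallskip
{\em Step 4.} Let $m=\frac1n\tr R$. Summing the second identity in \eqref{eq:X} over $T'$ and using \eqref{eq:step2}, we get $m-m_T=O(\delta^2+r/n)$. By \eqref{eq:BY}, \eqref{eq:mean2} and \eqref{eq:step3}, we then have $\alpha^\top B_T^\top R^{(T)}B_T\alpha=m+O(\delta)$ for all $\alpha\in\mathcal N_T$. So \eqref{eq:schur} and (a) give $\|(R_{TT})^{-1}+(z+m)I\|=O(\delta)$. Multiplying by $R_{TT}$, we obtain, for large $K$,
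\begin{equation}\label{eq:sc}
\|I+(z+m)R_{TT}\|\le\tfrac12\qquad\text{for every block }T .
\end{equation}
Averaging the diagonal entries gives $|1+(z+m)m|\le\frac12$, so $|z+m|\,|m|\ge\frac12$. Either $|z+m|\ge1$ or $|m|\le Z+1$, and in both cases $|z+m|\ge1/(2Z+2)$. Now \eqref{eq:sc} yields $\|R_{TT}\|\le3(Z+1)=L_0/2$. Thus $\Phi(z)\le\frac12$ if $K$ is large.

\medskip\noindent{\bf Conclusion.}
When $\im z=40$, we have $\|R\|\le\frac1{40}$, and $\|R^{(T)}\zeta\|\le\frac1{20}$ by (b) and \eqref{eq:mean1}. So $\Phi\le\frac12$ on the top side of $\mathcal D$. Resolvents are $n^2$-Lipschitz on $\mathcal D$, so $\Phi$ is $n^3$-Lipschitz. Descending the grid one point at a time, we find that $\Phi\le\frac12$ and \eqref{eq:sc} hold at every grid point. By \eqref{eq:sc}, $|R_{vv}|\ge1/(2Z+2L_0)$ at these points.

By continuity, $\Phi\le1$ and $|R_{vv}|\ge1/(3Z+3L_0)$ on all of $\mathcal D$. Then \eqref{eq:X} shows that $\|R_{TT'}\|\le L_0$ for all blocks, equal or not. Finally, $R^{(v)}_{uw}=R_{uw}-R_{uv}R_{vw}/R_{vv}$, so the theorem holds with $L=L_0+3(Z+L_0)L_0^2$.
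\end{proof}

We will also need the bound on somewhat larger sets.

\begin{corollary}\label{cor:res}
In the setting of Theorem \ref{thm:res}, fix an integer $b\ge1$ and a vertex $v$. Let $S\subseteq V\setminus\{v\}$ have size $br$ and be independent of $G-v$. With probability at least $1-n^{-D}$,
\[
\|R^{(v)}(E+i\eta)_{SS}\|\le bL\qquad\text{for all }E\in[-C_0,C_0].
\]
\end{corollary}

\begin{proof}
First let $v$ be the last vertex of the random ordering and $S$ the first $br$ vertices. Then $S$ is covered by $b$ blocks, and the bound follows from Theorem \ref{thm:res}. By symmetry, it holds with the same probability for every fixed pair $(v,S)$. For a fixed pair the event depends only on $G-v$, so we may average over $S$.
\end{proof}

\section{Nodal domains}

In this section $D$ is fixed, $C_0,L,K$ and $\eta$ are as in Theorem \ref{thm:res}, and $d\ge Kr$.

\subsection{Eigenvectors have subgaussian entries}

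\begin{theorem}[Subgaussian entries]\label{thm:subg}
With probability at least $1-2n^{-D}$, the conclusions of Theorem \ref{thm:res} hold, and every non-first eigenvector $f$ satisfies
\[
\|f\|_\infty^2\le L\eta\qquad\text{and}\qquad\|f\|_\psi\le16\sqrt{LK/n}.
\]
\end{theorem}

\begin{proof}
Given $G$, choose a $\frac12$-net of size at most $5^{LKr}$ in the unit sphere of each eigenspace of dimension at most $LKr$. These $n^{O(1)}$ vectors are independent of the blocks. With probability at least $1-n^{-D}$, they all satisfy the inequality of Lemma \ref{lem:blocks}. Assume this, together with the conclusions of Theorem \ref{thm:res}.

Let $\lambda$ be a non-first eigenvalue and $P$ the projection onto its eigenspace. Then $P\preceq\eta\im R(\lambda+i\eta)$. Taking traces, the eigenspace has dimension at most $L\eta n=LKr$. Moreover, each unit vector $f$ in it satisfies $\|f_T\|^2\le\|P_{TT}\|\le L\eta$ for every block $T$. This proves the first bound. It also shows that the net points have subgaussian norm at most $8\sqrt{L\eta/r}$. Passing from the net to the sphere costs a factor of $2$.
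\end{proof}

\begin{corollary}\label{cor:signs}
There is $\kappa=\kappa(D)\in(0,1)$ such that, on the event of Theorem \ref{thm:subg}, every non-first eigenvector $f$ satisfies $f\ge\kappa/\sqrt n$ on at least $\kappa n$ vertices.
\end{corollary}

\begin{proof}
Regard $x=\sqrt n\,f(u)$ as a random variable, with $u$ uniform in $V$. Then $\mathbb Ex^2=1$ and $\mathbb Ex^4=O_D(1)$. By H\"older's inequality, $\mathbb E|x|\ge(\mathbb Ex^4)^{-1/2}\ge5c_1$ for some $c_1=c_1(D)\in(0,1)$.

If $\lambda$ is the eigenvalue of $f$, then $(\lambda-\mu n)\langle f,\1\rangle=\langle f,H\1\rangle$. As in \cite{DLL}, this gives $|\mathbb Ex|\le C_0/(\mu n-C_0)=o(1)$. Consequently
\[
2c_1\le\mathbb E\max\{x,0\}\le c_1+\Pr[x\ge c_1]^{1/2},
\]
and we can take $\kappa=c_1^2$.
\end{proof}

\subsection{Ruling out exceptional vertices}

We now transfer Corollary \ref{cor:signs} from the whole graph to each neighborhood.

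\begin{theorem}[Neighborhoods see both signs]\label{thm:local}
If $d/r$ exceeds a sufficiently large constant depending on $D$, then the following holds with probability at least $1-n^{3-D}$. For every vertex $v$ and every non-first eigenvector $f$, at least $\kappa np/64$ neighbors of $v$ satisfy $f\ge\kappa/(4\sqrt n)$.
\end{theorem}

\begin{proof}
Put $\rho=\kappa^2/(64\sqrt{2LK})$. Choose an integer $b=b(D)$ so large that $k=br$ satisfies
\begin{equation}\label{eq:b}
n^9(3/\rho)^{2LKr}\exp(-\kappa^2k/32)\le n^{-D}.
\end{equation}
Order the neighbors of each vertex $v$ at random, and split them into $\lfloor|\Gamma(v)|/k\rfloor$ consecutive {\em groups} of size $k$ and a remainder. Fix $v$, condition on its degree, and let $S$ be its $j$th group for some $j$. Put
\[
\Gamma'=\Gamma(v)\setminus S,\qquad U=V\setminus(\Gamma'\cup\{v\}).
\]
The set $S$ is independent of $G-v$. Given both $G-v$ and $\Gamma'$, it is a uniformly random $k$-subset of $U$.

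\medskip\noindent{\bf A list of candidates.}
Let $W'$ be $W$ with row and column $v$ deleted. For real $E$, let $P$ be the spectral projection of $W'$ onto $[E-\eta,E+\eta]$. Let $M$ equal $(W'-E)^{-1}$ on the kernel of $P$, and zero on its range. We pad both matrices with zeros. Writing $\widehat R=R^{(v)}(E+i\eta)$ and comparing eigenvalues, we have
\begin{equation}\label{eq:calc}
P\preceq2\eta\im\widehat R,\qquad M^2\preceq\frac2\eta\im\widehat R,\qquad -\im\widehat R\preceq M-\re\widehat R\preceq\im\widehat R .
\end{equation}

Let $E$ and $t$ range over $n^{-4}$-nets of $[-C_0,C_0]$ and $[-1,1]$, each of size $O(n^4)$. Discard those $E$ for which $P$ has rank greater than $2LKr$. For each remaining $E$, let $g$ range over a $\rho$-net of the unit ball of the range of $P$, of size at most $(3/\rho)^{2LKr}$. The {\em candidates} are the vectors
\[
y=g-t\,M\1_{\Gamma'}/\sqrt d .
\]
They are determined by $G-v$ and $\Gamma'$. Call $y$ {\em rich} if $y\ge\kappa/(2\sqrt n)$ on at least $\kappa n/4$ vertices of $U$. Call the group $S$ {\em good} if
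\begin{enumerate}
\item[(A)] $\|R^{(v)}(E+i\eta)_{SS}\|\le bL$ for all $E\in[-C_0,C_0]$, and
\item[(B)] every rich candidate satisfies $y\ge\kappa/(2\sqrt n)$ on at least $\kappa k/8$ vertices of $S$.
\end{enumerate}

By Corollary \ref{cor:res}, (A) fails with probability at most $n^{-D}$. By Hoeffding's inequality for sampling without replacement \cite{Hoe}, a given rich candidate violates (B) with probability at most $\exp(-\kappa^2k/32)$. So by \eqref{eq:b}, (B) also fails with probability at most $n^{-D}$. A given degree is below $np/2$ with probability at most $e^{-np/9}$. Hence, with probability at least $1-n^{3-D}$, all groups of all vertices are good, all degrees are at least $np/2\ge k$, and the event of Theorem \ref{thm:subg} occurs. We assume this from now on.

\medskip\noindent{\bf Every eigenvector is close to a candidate.}
Let $f$ be a non-first eigenvector with eigenvalue $\lambda$, and let $S$ be a group of $v$. Choose $E$ and $t$ within $n^{-4}$ of $\lambda$ and $f(v)$. By \eqref{eq:calc} and Theorem \ref{thm:res}, $\tr P\le2\eta nL=2LKr$, so $E$ was not discarded. Choose $g$ with $\|Pf-g\|\le\rho$, and let $y$ be the resulting candidate.

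On $V\setminus\{v\}$, the eigenvalue equation for $f'=f_{V\setminus\{v\}}$ reads
\[
(W'-E)f'=-f(v)\1_{\Gamma(v)}/\sqrt d+(\lambda-E)f' .
\]
Apply $M$ to both sides. Since $M(W'-E)f'=f'-Pf$ and $\|M\|\le1/\eta\le n$, we obtain
\[
h:=f'-y=h_1+h_2+h_3,\qquad h_1=Pf-g,\quad h_2=-f(v)M\1_S/\sqrt d,\quad\|h_3\|\le n^{-2}.
\]
By (A) and \eqref{eq:calc},
\[
\|P_{SS}\|\le2\eta bL,\qquad \|M\1_S\|^2\le 2bLk/\eta,\qquad\|M_{SS}\|\le2bL .
\]
The vector $h_1$ lies in the range of $P$, and $f(v)^2\le L\eta$. Therefore
\begin{align*}
\|h_1\|^2&\le\rho^2, & \|(h_1)_S\|^2&\le2\eta bL\rho^2=2LK\rho^2\cdot\frac kn,\\
\|h_2\|^2&\le2L^2b^2\,\frac rd, & \|(h_2)_S\|^2&\le\frac{L\eta}{d}(2bL)^2k=4L^3Kb^2\,\frac rd\cdot\frac kn .
\end{align*}
By the choice of $\rho$, if $d/r$ is large enough then $\|h\|\le\kappa^2/16$ and $\|h_S\|\le(\kappa^2/16)\sqrt{k/n}$. It follows that
\begin{equation}\label{eq:few}
|h|>\frac{\kappa}{4\sqrt n}\quad\text{on at most $\kappa n/16$ vertices of $V$ and at most $\kappa k/16$ vertices of $S$.}
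\end{equation}

\medskip\noindent{\bf Counting neighbors.}
By Corollary \ref{cor:signs}, the set $Q=\{f\ge\kappa/\sqrt n\}$ has at least $\kappa n$ elements. If $|Q\cap\Gamma(v)|\ge\kappa n/3$, we are done. Otherwise, for each group $S$ of $v$ we have $|Q\cap U|\ge\kappa n/2$, and \eqref{eq:few} shows that the candidate $y$ is rich. By (B) and \eqref{eq:few}, at least $\kappa k/16$ vertices of $S$ satisfy $f\ge\kappa/(4\sqrt n)$. The groups are disjoint and cover at least $|\Gamma(v)|/2\ge np/4$ vertices. Summing over them finishes the proof.
\end{proof}

The main theorem now follows by expansion.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorems \ref{thm:subg} and \ref{thm:local} with $D+4$ in place of $D$. The first gives (iii). The second, applied to $f$ and $-f$, gives (ii).

For (i), note that $\|H\|\le C_0$ implies
\[
\big|\1_S^\top A\1_{S'}-p|S||S'|\big|\le C_0\sqrt{np\,|S||S'|}\qquad\text{for all }S,S'\subseteq V.
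\]
Let $S$ be a component of the graph induced on $\{f>0\}$. By (ii), each of its vertices has at least $cnp$ neighbors in $S$. Thus $cnp\le p|S|+C_0\sqrt{np}$, and so $|S|\ge cn/2$. If $S'$ were a second component, then $\1_S^\top A\1_{S'}=0$ would force $\sqrt{|S||S'|}\le C_0n/\sqrt{np}=o(n)$, which is impossible. Hence $\{f>0\}$ is nonempty and connected. By (ii), every zero of $f$ has a neighbor in this set, so $\{f\ge0\}$ is connected too. The same applies to $-f$. Every nodal domain lies in $\{f\ge0\}$ or $\{f\le0\}$, and neither of these sets contains the other, so (i) follows.
\end{proof}

\subsection{Future directions}

Theorems \ref{thm:main} and \ref{thm:lower} locate the transition only up to a constant factor, and the constant $C$ produced by our proof is very large.

\begin{question}
Is there a sharp threshold $np\sim\beta_c\log n$ for the property that all non-first eigenvectors have exactly two nodal domains? If so, is $\beta_c$ strictly larger than $1/(\log4-1)$?
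\end{question}

Theorem \ref{thm:main} shows that both domains have linear size. It does not show that they are balanced, as was done for denser graphs in \cite{HR}, and it does not exclude zero coordinates.

\begin{question}
For $C\log n\le np\le n/2$, is it almost surely true that the two strong domains of every non-first eigenvector cover $V$ and have $(\frac12+o(1))n$ vertices each?
\end{question}

\bigskip
\begin{center}
{\bf APPENDIX}
\end{center}
\appendix

\section{Many nodal domains at smaller densities}\label{app:lower}

Here $np=\beta\log n$ with $0<\beta<1/(\log4-1)$ fixed, so that $d=(1-o(1))np$. Constants may depend on $\beta$. We use two results of Alt, Ducatez and Knowles.

\begin{fact}[{\cite[Cor.~2.4 and Prop.~6.1]{ADK}}]\label{fact:adk}
Let $a>2$ be the solution of $\beta(a\log a-a+1)=1$. Almost surely, the least eigenvalue of $A/\sqrt{np}$ is $-a/\sqrt{a-1}+o(1)$, and
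\[
\pm\frac{A-\mathbb EA}{\sqrt{np}}\preceq(1+o(1))I+\mathrm{diag}\Big(\frac{|\Gamma(v)|}{np}\Big)_{v\in V}.
\]
\end{fact}

The last eigenvector turns out to live on a forest, where minimality forces its signs to alternate. Decay away from vertices of high degree is a central theme of \cite{ADKloc}. The principle that localization on a tree-like set produces single-vertex domains appears, for regular graphs, in \cite{GMMS}.

\begin{proof}[Proof of Theorem \ref{thm:lower}]
Choose $\varepsilon\in(0,1)$ with $a/\sqrt{a-1}>2+3\varepsilon$. Let $S$ be the set of vertices of degree at least $(1+\varepsilon)np$, and $U=V\setminus S$. Let $F$ be the set of vertices within distance $\ell=\lfloor(\log n)^{3/4}\rfloor$ of $S$.

\medskip\noindent{\bf Almost surely $F$ induces a forest.}
For $s=O(\ell)$, the expected number of $s$-vertex trees in $G$ is at most $n(enp)^s=n^{1+o(1)}$. A vertex of such a tree that belongs to $S$ has at least $(1+\varepsilon/2)np$ neighbors outside the tree. By Chernoff's bound this has probability at most $n^{-c}$ for some constant $c>0$, independently for different vertices of the tree.

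Fix an integer $j>1/c$. Among trees of size at most $7j\ell$, the expected number containing $j$ vertices of $S$ is at most $n^{1-cj+o(1)}$. The expected number that meet $S$ and whose vertex set spans a further edge is at most $pn^{1-c+o(1)}$. Both tend to zero, so almost surely there are no such trees.

Consider a component of $G[F]$. Its vertices in $S$ are linked to one another by chains of paths of length at most $2\ell+1$. So there are fewer than $j$ of them, or else we would find a tree of the first kind. The component therefore has diameter at most $j(2\ell+1)$. If it contained a cycle, breadth-first search from one of its vertices in $S$ would produce a tree of the second kind.

\medskip\noindent{\bf The eigenvector lives on $F$.}
Let $\lambda$ be the least eigenvalue of $W$, let $f$ be a corresponding eigenvector, and put $Q=W-\lambda$. Almost surely all degrees are $O(d)$, so $0\preceq Q\preceq NI$ with $N=2\|W\|=O(\sqrt d)$. By Fact \ref{fact:adk} and $\mathbb EA\succeq-pI$, we have $\lambda\le-2-3\varepsilon$ and $W_{UU}\succeq-(2+2\varepsilon)I$. Thus $Q_{UU}\succeq\varepsilon I$, and $Qf=0$ gives
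\[
f_U=-Q_{UU}^{-1}W_{US}f_S=-\frac1N\sum_{i\ge0}\Big(I-\frac{Q_{UU}}N\Big)^iW_{US}f_S .
\]
The first equality shows that $\|f_S\|^2=\Omega(1/d)$. The $i$th term of the series is supported within distance $i+1$ of $S$. Therefore
\[
\|f_{V\setminus F}\|\le\frac N\varepsilon\Big(1-\frac\varepsilon N\Big)^{\ell}\le d^{-20}.
\]

\medskip\noindent{\bf The signs alternate.}
Let $\sigma:F\to\{\pm1\}$ be a proper coloring of the forest. Let $g=\sigma|f|$ on $F$ and $g=0$ elsewhere. Writing $x_+=\max\{x,0\}$ and using $Qf=0$,
\[
g^\top Qg+\frac4{\sqrt d}\sum_{uw\in E(G[F])}\big(f(u)f(w)\big)_+=f_F^\top Qf_F=f_{V\setminus F}^\top Qf_{V\setminus F}\le Nd^{-40}.
\]
Both terms on the left are nonnegative, and $\|Qg\|^2\le Ng^\top Qg$. So the quantities
\[
e(u)=(Qg)(u)^2+\sum_{w\in\Gamma(u)\cap F}\big(f(u)f(w)\big)_+\qquad(u\in F)
\]
sum to $O(d^{-39})$. Each $u$ is within distance $2$ of $O(d^2)$ vertices, and $\|f_S\|^2=\Omega(1/d)$. By averaging, there is $v\in S$ such that $e(u)<d^{-10}f(v)^2$ for every $u$ within distance $2$ of $v$. In particular $f(v)\ne0$.

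For such $u$, all neighbors of $u$ lie in $F$, so
\[
\sigma(u)(Qg)(u)=|\lambda||f(u)|-\frac1{\sqrt d}\sum_{w\in\Gamma(u)}|f(w)| .
\]
Hence $|\lambda||f(u)|\ge|f(w)|/\sqrt d-d^{-5}|f(v)|$ for each $w\in\Gamma(u)$. Since $|\lambda|=O(\sqrt d)$, we get $|f|=\Omega(|f(v)|/d)$ at distance $1$ from $v$, and then $|f|=\Omega(|f(v)|/d^2)$ at distance $2$.

Now let $u\in\Gamma(v)$ and $w\in\Gamma(u)$. Then $|f(u)f(w)|=\Omega(f(v)^2/d^3)>e(u)$, which forces $f(u)f(w)<0$. So each neighbor of $v$ is a nodal domain by itself, and $v$ has at least $np$ neighbors.
\end{proof}

\end{document}
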